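\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Fano fourfolds of index one containing affine four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Few Fano manifolds of Picard number one contain an affine space as an open subset, and few carry a vector field. Hirzebruch \cite[Problem 27]{Hir} asked for all compactifications of $\C^n$ with $b_2=1$. The projective ones are Fano. In dimension three they are classified, and every index occurs \cite{Fur}. In dimension four, indices $5$ and $4$ are realized by $\PP^4$ and the quadric, index $3$ by the quintic del Pezzo fourfold \cite{Pro}, and index $2$ by the Mukai fourfolds of genus $10$ \cite{PZ}. To our knowledge no example of index one was known, nor any Fano fourfold of Picard number one and index one with infinite automorphism group.

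By \cite{Wahl}, a nontrivial $\C^*$-action on a Fano manifold of Picard number one fixes a divisor only on projective space. For fourfolds, Lindsay recently treated fixed surfaces \cite[Theorem A, Lemma 4.3]{Lin}:

\begin{thm}\label{Lindsay}
Let $X$ be a smooth Fano fourfold of Picard number one with an effective $\C^*$-action having a fixed component of dimension at least two. Then $X$ is $\PP^4$, the quadric, the quintic del Pezzo fourfold or a Mukai fourfold of degree $14$, or else $X$ has index one, $K_X^4=86$, $b_4=14$, and
\begin{itemize}
\item[$(*)$] the fixed locus consists of two planes with normal weights $(1,1)$ and $(-1,-1)$, six points with weights $(-1,-1,1,2)$, and six points with weights $(1,1,-1,-2)$.
\end{itemize}
\end{thm}

Whether the last case occurs is left open in \cite{Lin}. We show that it does, and that it yields the missing compactifications of $\C^4$.

\begin{thm}\label{Main}
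There are smooth complex Fano fourfolds $X$ with $\Pic X=\Z K_X$ such that:
\begin{itemize}
\item[(i)] $X\setminus\Delta\cong\Aff^4$ for a prime divisor $\Delta\in|-K_X|$.
\item[(ii)] $\Aut^0(X)\cong\C^*$, and the fixed locus is as in $(*)$.
\item[(iii)] $K_X^4=86$, $h^0(-K_X)=24$, $b_3=0$, $b_4=14$, and $|-K_X|$ is base point free.
\end{itemize}
They depend on seven moduli. In particular, every index from $1$ to $5$ occurs among the compactifications of $\C^4$ with $b_2=1$.
\end{thm}

The fourfolds are given by a formula. Multiply vectors of $\C^6$ coordinate by coordinate. Let $A,U\subset\C^6$ be subspaces of dimensions $3$ and $2$ whose Pl\"ucker coordinates are all nonzero. On the plane $\PP(A)$ let $\cK$ be the rank two bundle with fibre $\{y\in\C^6: xy\in U\}$ at $[x]$, and put
\begin{equation}\label{formula}
X(A,U)=\Proj\bigoplus_{m\ge0}\Big(\bigoplus_{k\ge0}H^0\big(\PP(A),(\Sym^k\cK^*)(m-k)\big)\Big).
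\end{equation}
We prove Theorem~\ref{Main} for $X=X(A,U)$ with $A$ and $U$ general. There is also a converse.

\begin{thm}\label{Converse}
A smooth Fano fourfold of Picard number one and index one with a nontrivial $\C^*$-action fixing a surface is isomorphic to some $X(A,U)$.
\end{thm}

Note that we do not determine which special pairs $(A,U)$ give smooth fourfolds. The classification of all compactifications of $\C^4$ with $b_2=1$ also remains open, as does that of the actions fixing only points and curves.

The proof studies the threefold $\PP(\cK)$. It contains six curves with normal bundle $\cO(-1)\oplus\cO(-2)$, and flipping them gives a singular Fano threefold $T$. The main step is to show that the pair $(A^\perp,U)$ gives the same $T$, approached from the other side of its nef cone. This determines the Cox ring of $\PP(\cK)$ well enough to cover $X$ by smooth charts. Two of these families of charts are vector bundles over planes, and they contain the affine spaces.

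The fixed point data of \cite{Lin} led us to the construction, but Theorem~\ref{Lindsay} is used only for Theorem~\ref{Converse}. Building a $\C^*$-variety from a sequence of flips is an idea of \cite{Tha,Wlo}, developed for Mori dream spaces in \cite{ORSW}. The dual of $\cK$ is a Steiner bundle with six unstable lines in the sense of \cite{DK}, and $A\mapsto A^\perp$ is Coble's association \cite{DO}.

\subsubsection*{Notation}
We work over $\C$. Projectivizations consist of lines, and $\Tot N$ is the total space of a bundle $N$. The standard basis of $\C^6$ is $e_1,\dots,e_6$, and $\perp$ refers to the form $\sum v_iw_i$. For a subspace $W\subset\C^6$ we put $W_i=\{w\in W:w_i=0\}$. We write $A'=A^\perp$ and $B=U^\perp$. A divisor class keeps its name under birational maps that are isomorphisms in codimension one.

\section{A Steiner bundle}\label{Steiner}

Let $U^{(i)}$ be obtained from $U$ by setting the $i$-th coordinate equal to zero. We assume the following for both $W=A$ and $W=A'$.
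\begin{itemize}
\item[(G1)] All Pl\"ucker coordinates of $W$ and of $U$ are nonzero.
\item[(G2)] The products of two vectors of $W$ span $\C^6$.
\item[(G3)] For all $y\in\C^6$ and all $i$, we have $U\not\subset yW$ and $U^{(i)}\ne yW_i$.
\end{itemize}
By (G1), a nonzero vector of $W$ has at most two zero coordinates, and a nonzero vector of $U$ has at most one. So no three of the lines $L_i=\PP(A_i)\subset\PP(A)$ meet. Condition (G2) says that the six lines are not tangent to a conic, which holds for general $A$. Condition (G3) excludes a subset of dimension at most $7$ in $\Gr(2,6)$, and subsets of dimension at most $4$ in $\Gr(2,5)$, so it holds for general $U$. One more condition on $U$ is added in Section~\ref{Assoc}.

By (G1) the map $y\mapsto xy \bmod U$ is onto for all nonzero $x\in A$. This gives the exact sequence
\begin{equation}\label{seq}
0\to\cK\to\C^6\otimes\cO\to(\C^6/U)\otimes\cO(1)\to0
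\end{equation}
on $\PP(A)$, and a $\PP^1$-bundle
\[
\pi:P=\PP(\cK)=\{([x],[y])\in\PP(A)\times\PP^5: xy\in U\}\to\PP(A).
\]
Let $\eta$ and $H$ be the hyperplane classes of the two factors. Put $\xi=H-\eta$ and $M=-K_P$. Since $P$ is cut out by four divisors of class $\eta+H$, we have $M=2H-\eta$ and
\[
\eta^3=0,\qquad \eta^2H=1,\qquad \eta H^2=4,\qquad H^3=6.
\]
The classes $M,\xi$ form a basis of $\Pic P$, and
\begin{equation}\label{classes}
\eta=M-2\xi,\qquad H=M-\xi,\qquad (M+\tau\xi)^3=6-9\tau-12\tau^2-3\tau^3 .
\end{equation}
Let $C_i=L_i\times\{[e_i]\}\subset P$ and $P^\circ=P\setminus\bigcup C_i$. Then $H\cdot C_i=0$ and $\xi\cdot C_i=M\cdot C_i=-1$.

\begin{lem}\label{fibres}
If $y\neq0$ is not a multiple of some $e_i$, then $\{x\in A:xy\in U\}$ has dimension at most one. Thus $P\to\PP^5$ contracts the $C_i$ and is injective on $P^\circ$.
\end{lem}

\begin{proof}
Let $s\ge2$ be the number of nonzero coordinates of $y$. If $s\le4$, then $xy\in U$ forces $xy=0$, so $x$ has at least two prescribed zero coordinates. If $s\ge5$, multiplication by $y$ is injective on $A$. For $s=5$ its image meets $U$ inside a line $U_j$. For $s=6$ use (G3).
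\end{proof}

\begin{lem}\label{normal}
The normal bundle of $C_i$ in $P$ is $\cO(-1)\oplus\cO(-2)$.
\end{lem}

\begin{proof}
Its degree is $M\cdot C_i-2=-3$, so it suffices to show that it has no sections. A tangent vector of $P$ at $([x],[e_i])$ is a pair $(\dot x,\dot y)$ with $\dot y_i=0$ and $\dot xe_i+x\dot y\in U$. If $\dot y=0$, then $\dot x\in A_i$. So $\dot y$ embeds the normal bundle in a trivial bundle, and a nonzero section is a constant vector $\dot y\ne0$ with $\dot yA_i\subset U^{(i)}$.

Nonzero vectors of $U^{(i)}$ have at least four nonzero coordinates, hence so does $\dot y$. Multiplication by $\dot y$ is then injective on $A_i$, and $\dot yA_i=U^{(i)}$. This contradicts (G3).
\end{proof}

\begin{lem}\label{stable}
$H^0(\cK(2))=0$, and all endomorphisms of $\cK$ are scalar.
\end{lem}

\begin{proof}
A section of $\cK(2)$ is a vector $y(x)$ of quadratic forms such that the cubic map $u(x)=xy(x)$ takes values in $U$. At each point $L_i\cap L_j$ two coordinates of $u$ vanish, so $u$ vanishes there. Every $L_i$ contains five such points. Hence $u$ vanishes on all six lines, and $u=0$. As $c_1(\cK(2))=0$, the bundle $\cK$ is stable, and therefore simple.
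\end{proof}

\section{Six flips}\label{Flips}

Let $P\xrightarrow{\rho}Q\to\PP^5$ be the Stein factorization. Then $\rho$ contracts $C_i$ to a point $b_i$ and is an open embedding on $P^\circ$. Consider the sheaf of graded algebras
\[
\cS=\bigoplus_{j\in\Z}\rho_*\cO(j\xi)
\]
on $Q$, and the polynomial ring $S=\C[s_1,s_2,t,w]$ with variables of degrees $-1,-1,1,2$. Let $\widehat S_0$ be the completion of $S_0$ at the origin.

\begin{lem}\label{local}
There are compatible isomorphisms $\widehat\cO_{Q,b_i}\cong\widehat S_0$ and $\cS\otimes\widehat\cO_{Q,b_i}\cong S\otimes_{S_0}\widehat S_0$, the second one of graded algebras.
\end{lem}

\begin{proof}
We argue as in Grauert's linearization theorem \cite{Gra}. Let $I$ be the ideal of $C=C_i$ and $\widehat P$ the completion of $P$ along $C$. By Lemma~\ref{normal},
\begin{equation}\label{graded}
(I^n/I^{n+1})(j\xi)\cong\bigoplus_{c+d=n}\cO_C(c+2d-j).
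\end{equation}
This sheaf has no $H^1$ if $n\ge j-1$. Hence the following sections lift to $\widehat P$: a basis $s_1,s_2$ of $H^0(\cO_C(-\xi))$, a generator $t$ of the trivial summand of $(I/I^2)(\xi)$, and a generator $w$ of the trivial summand of $(I/I^2)(2\xi)$.

The monomials $s_1^as_2^bt^cw^d$ of degree $j$ with $c+d=n$ give a basis of the sections of \eqref{graded}. So every section of $\cO(j\xi)$ on $\widehat P$ is uniquely a series in the monomials of degree $j$. The lemma follows from the theorem on formal functions.
\end{proof}

Away from the $b_i$, the algebra $\cS$ is generated by a line bundle and its inverse. By the lemma and faithful flatness, $\cS$ is finitely generated, and
\[
Y=\Spec_Q\cS
\]
is a smooth fourfold with a $\C^*$-action. It is a $\C^*$-bundle over $P^\circ$. Over each $b_i$ it has exactly one fixed point, with weights $(-1,-1,1,2)$.

Define $T=\Proj_Q\bigoplus_{j\ge0}\cS_j$. This is a normal projective threefold in which $C_i$ is replaced by a curve $C_i^+=\PP(1,2)$ with coordinates $t,w$. On $T$ the class $H$ is Cartier and base point free, and $2\xi$ is Cartier and ample over $Q$. So $T$ is $\mathbb Q$-factorial of Picard number two.

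\begin{lem}\label{cubic}
On $T$ we have $(M+\tau\xi)^3=9-3\tau^2$. In particular $M^3=9$ and $M^2\xi=\xi^3=0$.
\end{lem}

\begin{proof}
Let $p,q$ be the projections from the graph of $P\dashrightarrow T$. In the local model, $p$ is the blow-up of the ideal $(t^2,w)$. Its exceptional Cartier divisor over $C_i$ is $2G_i$ with $G_i=C_i\times C_i^+$, and $p^*\xi-q^*\xi=G:=\sum G_i$. Since $\xi\cdot C_i=-1$ and $\xi\cdot C_i^+=\frac12$, we get $G\cdot p^*\xi\cdot q^*\xi=-3$.

For $D=H+c\xi$ we have $G\cdot(p^*D)^2=G\cdot(q^*D)^2=0$, and therefore
\[
(q^*D)^3-(p^*D)^3=-c\,G\cdot p^*D\cdot q^*D=3c^3 .
\]
Take $c=1+\tau$ and use \eqref{classes}.
\end{proof}

By Lemma~\ref{fibres}, for $([x],[y])\in P^\circ$ the map $A\to\C^6/U$, $a\mapsto ya$, has kernel $\C x$. So $U+yA$ has dimension four, and we obtain a morphism
\[
\psi:P^\circ\to\Gr(2,B),\qquad \psi([x],[y])=(U+yA)^\perp=B\cap(yA)^\perp .
\]

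\begin{lem}\label{nef}
$M$ is nef on $T$.
\end{lem}

\begin{proof}
The images of the maps $a\mapsto ya$ form a subbundle of $(\C^6/U)\otimes\cO_{P^\circ}$. It is isomorphic to $(A\otimes\cO/\cO(-\eta))(-H)$, so its determinant is $\eta-2H=-M$. Hence $|M|$ has no base points on $P^\circ$. The only curves of $T$ that do not meet $P^\circ$ are the $C_i^+$, and $M\cdot C_i^+=\xi\cdot C_i^+>0$.
\end{proof}

\section{Association of the six lines}\label{Assoc}

Objects constructed from the pair $(A',U)$ are marked by a prime. We compare $P$ and $P'$ through their maps to $\Gr(2,B)$.

For a two-dimensional subspace $\Lambda\subset\C^6$, call $y\in\C^6$ a \emph{solution} for $\Lambda$ if $\Lambda\subset(yA)^\perp$, or equivalently $y\Lambda\subset A'$. These are six linear equations in $y$. The vector $e_i$ is a solution exactly when $\Lambda$ lies in the $i$-th coordinate hyperplane.

\begin{lem}\label{sym}
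$\Lambda$ has a nonzero solution with respect to $A$ if and only if it has one with respect to $A'$.
\end{lem}

\begin{proof}
We may assume that $\Lambda$ lies in no coordinate hyperplane. It then has a basis $v,w$ without zero coordinates. A nonzero solution with respect to $A$ exists exactly when $vA+wA\ne\C^6$. Taking orthogonal complements, this means $v^{-1}A'\cap w^{-1}A'\ne0$. Multiplying by $vw$, it means $wA'\cap vA'\ne0$, that is, $vA'+wA'\neq\C^6$.
\end{proof}

Let $\cW\subset\PP^5\times\Gr(2,6)$ be the set of pairs $([y],\Lambda)$ such that $y$ is a solution for $\Lambda$, $[y]$ is none of the $[e_i]$, and the solution space of $\Lambda$ has dimension at least two.

\begin{lem}\label{dim}
$\dim\cW\le5$.
\end{lem}

\begin{proof}
Let $\cW_s$ be the part of $\cW$ where $y$ has $s$ nonzero coordinates. Then $\dim yA=\min(s,3)$. So $\dim\cW_2\le1+4$, and $\dim\cW_s\le(s-1)+2\le5$ for $s=3,4$. For $s=5,6$ we use that $(\C^*)^6$ acts on $\cW$ by $(y,\Lambda)\mapsto(g^{-1}y,g\Lambda)$.

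\emph{The case $s=6$.} It suffices to show that only finitely many $\Lambda$ occur with $y=(1,\dots,1)$. So let $\Lambda\subset A'$ be different from the six subspaces $A'_i$, and suppose $z\Lambda\subset A'$ for a nonconstant vector $z$. The map $\Lambda\to A'/\Lambda$ induced by $z$ has a kernel, so there is a nonzero $v\in\Lambda$ with $zv\in\Lambda$.

If $zv=cv$ with $c\in\C$, then $z-c$ has at least four zero coordinates. This gives $(z-c)\Lambda=0$ and so $z=c$, which is excluded. Hence $\Lambda=\langle v,zv\rangle$, the vector $v$ has no zero coordinate, and $z^2v\in A'$.

If $v,zv,z^2v$ were dependent, $z$ would take only two values, one of them, say $c$, at least three times. Then $(z-c)v$ would be a nonzero vector of $A'$ with three zero coordinates. Therefore $A'=\langle v,zv,z^2v\rangle$. The products of two vectors of $A'$ now lie in the span of the five vectors $z^kv^2$, $0\le k\le4$, contrary to (G2). Thus $\dim\cW_6\le5$.

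\emph{The case $s=5$.} Let $y_j=0$. The pairs with $e_j\in\Lambda$ form a set of dimension $4+1$, so assume $e_j\notin\Lambda$. Normalize the other coordinates of $y$ to be $1$. Then $y\Lambda=A'_j$.

Let $z$ be a solution with $z_j=0$. It preserves $A'_j$ and has an eigenvector there, with eigenvalue $c$ say. The eigenvector has at least four nonzero coordinates, so $z-cy$ has at most one. Hence $(z-cy)A'_j=0$ and $z=cy$.

Consequently $[y]$ is determined by $\Lambda$ and $j$. If the pair lies in $\cW$, there is a solution $z$ with $z_j\ne0$, and $z+cy$ has no zero coordinate for general $c$. So $\Lambda$ lies in the image of $\cW_6$, which has dimension at most $5$.
\end{proof}

The subspaces $B$ containing a given $\Lambda$ have codimension $4$ in $\Gr(4,6)$. Hence the following holds for general $U$, and we assume it from now on.
\begin{itemize}
\item[(G4)] The pairs in $\cW$ or in $\cW'$ with $\Lambda\subset B$ form a set of dimension at most one.
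\end{itemize}

Let $V\subset\Gr(2,B)$ be the set of $\Lambda$ that have a nonzero solution. By Lemma~\ref{sym}, $V=V'$. It contains the six distinct planes $\Sigma_i=\Gr(2,B_i)$.

Suppose that $\Lambda\subset B$ has a solution $y\ne0$ that is not a multiple of any $e_i$. Then $\dim(U+yA)\le4$, so $[y]$ comes from a unique point of $P^\circ$, and $\psi$ maps this point to $\Lambda$. Thus
\[
V=\psi(P^\circ)\cup\Sigma_1\cup\dots\cup\Sigma_6 .
\]
Since $V$ is the zero set of a determinant, its components have dimension at least three. So $V$ is an irreducible threefold, and both $\psi(P^\circ)$ and $\psi'(P'^\circ)$ are dense in it. By (G4), the set $Z\subset P^\circ$ corresponding to $\cW$ has dimension at most one. It contains each $\psi^{-1}(\Sigma_i)$, and $\psi$ is injective outside $Z$.

\begin{lem}\label{small}
The map $\varphi=\psi'^{-1}\circ\psi:P\dashrightarrow P'$ is an isomorphism in codimension one.
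\end{lem}

\begin{proof}
Let $V^\circ$ be the complement in $V$ of the $\Sigma_i$ and of the closures of $\psi(Z)$ and $\psi'(Z')$. The complement of $\psi^{-1}(V^\circ)$ in $P$ has dimension at most one. The graph of $\psi^{-1}(V^\circ)\to V^\circ$ is the closed subset of $P\times V^\circ$ where $y$ is a solution for $\Lambda$. So this map is proper and bijective. As its source is smooth, it is the normalization of $V^\circ$. The same holds for $\psi'$.
\end{proof}

We identify $\Pic P$ with $\Pic P'$ by $\varphi$. Then $M=M'$. Let $\Gamma$ be the normalized graph of $T\dashrightarrow T'$, with projections $p$ and $q$. A divisor on $\Gamma$ is $p$-exceptional if and only if it is $q$-exceptional.

We use the negativity lemma \cite[Lemma 3.39]{KM}: a $p$-exceptional $\mathbb Q$-Cartier divisor whose negative is $p$-nef is effective. Since $M$ is nef on $T$ and on $T'$, applying it to $p$ and to $q$ gives
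\begin{equation}\label{crepant}
p^*M=q^*M .
\end{equation}

\begin{claim}\label{opposite}
$\xi'=-\xi$. Hence $H'=M+\xi$ and $\eta'=M+2\xi$.
\end{claim}

\begin{proof}
By \eqref{crepant}, the linear form $D\mapsto M^2\cdot D$ is the same on $T$ and on $T'$. By Lemma~\ref{cubic} it is nonzero and vanishes on the primitive classes $\xi$ and $\xi'$. So $\xi'=\pm\xi$.

Suppose $\xi'=\xi$. Then $\eta'=\eta$ and $H'=H$. The class $\eta+H$ is ample on $P$ and on $P'$, so $\varphi$ is an isomorphism. It maps each $C_i$ to some $C'_k$.

We show that $k=i$. A general $\Lambda\in\Sigma_i$ lies in no other $\Sigma_l$, and in neither $\psi(P^\circ)$ nor $\psi'(P'^\circ)$. Write $\Lambda=\lim\psi(r_n)=\lim\psi'(\varphi(r_n))$, where $r_n\in P^\circ$ converges to a point $r\in P$. The $y$-coordinate of $r$ is a solution for $\Lambda$, so $r\in C_i$. In the same way $\varphi(r)\in C'_i$.

Thus $\varphi$ induces a linear isomorphism $A\to A'$ taking $A_i$ to $A'_i$ for every $i$. Such a map is multiplication by some $g\in(\C^*)^6$. But $gA=A^\perp$ says that $g$ is orthogonal to all products of two vectors of $A$, which contradicts (G2).
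\end{proof}

\begin{claim}\label{same}
The map $T\dashrightarrow T'$ is an isomorphism.
\end{claim}

\begin{proof}
The classes $M$ and $H$ are nef on $T$, which has Picard number two. So $M-\frac12\xi$ is ample on $T$. Likewise $M+\frac12\xi$ is ample on $T'$. Therefore
\[
\Theta=p^*(M-\tfrac12\xi)+q^*(M+\tfrac12\xi)
\]
is ample on $\Gamma$. The divisor $G=p^*\xi-q^*\xi$ is exceptional, and $-G$ is $p$-nef by \eqref{crepant}. So $G$ is effective.

The product of $G$ with two classes pulled back from the same threefold is zero. As $\xi^3=0$ on $T$ and on $T'$, we get
\[
0=(p^*\xi)^3-(q^*\xi)^3=G\cdot p^*\xi\cdot q^*\xi .
\]
Using \eqref{crepant} again, $G\cdot\Theta^2=-\frac12\,G\cdot p^*\xi\cdot q^*\xi=0$. Hence $G=0$, and $p^*D=q^*D$ for every class $D$. So $T$ and $T'$ have the same nef cone and a common ample class, and the claim follows.
\end{proof}

\section{Construction of the fourfold}\label{Fourfold}

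Let $R_{m,j}=H^0(P,mM+j\xi)$ and $R=\bigoplus_{m,j\in\Z}R_{m,j}$. These spaces can be computed on any of $P$, $T$ and $P'$. Intersecting with the fibres of $\pi$ and $\pi'$ shows that $R_{m,j}=0$ unless $|j|\le2m$.

We grade $R$ by $m$ and put $X=\Proj R$. Since $\pi_*\cO(\xi)=\cK^*(-1)$, this is the variety \eqref{formula}, with $k=j+2m$. The grading by $j$ defines a $\C^*$-action on $X$. By \eqref{classes} and Claim~\ref{opposite}, $R$ contains the following coordinate functions, all with $m=1$:
\[
x\in A^*=R_{1,-2},\qquad y_i\in R_{1,-1},\qquad y'_i\in R_{1,1},\qquad x'\in A'^*=R_{1,2}.
\]

\begin{lem}\label{finite}
$R$ is a finite module over the subring generated by these elements.
\end{lem}

\begin{proof}
Let $L_1,L_2$ be line bundles on a projective variety, generated by spaces of sections $V_1,V_2$, and let $F$ be a coherent sheaf. Then $\bigoplus_{a,b\ge0}H^0(F\otimes L_1^a\otimes L_2^b)$ is a finite module over $\Sym(V_1\oplus V_2)$. This is Serre's finiteness theorem on the projective bundle associated with $L_1\oplus L_2$.

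On $P$, with the classes $\eta,H$, this covers the degrees $-2m\le j\le-m$. On $P'$, with $\eta',H'$, it covers $m\le j\le2m$. By Claim~\ref{same}, both $H$ and $H'$ are Cartier on $T$, generated by the $y_i$ and the $y'_i$. Taking $F=\cO_T$ and $F=\cO_T(M)$ covers $|j|\le m$.
\end{proof}

So $X$ is a projective variety, and $L=\cO_X(1)$ is an ample line bundle generated by the sections $x,y_i,y'_i,x'$. For each such section $f$, let $X_f$ be the affine open set where $f\neq0$. Put $N=\cK(1)$.

\begin{lem}\label{charts}
The open sets $\bigcup X_x$, $\bigcup X_{y_i}$, $\bigcup X_{y'_i}$ and $\bigcup X_{x'}$ are isomorphic to $\Tot N$, $Y$, $Y'$ and $\Tot N'$. The isomorphisms are equivariant, with the action inverted on the last two. In particular $X$ is a smooth fourfold.
\end{lem}

\begin{proof}
Let $f=x$ or $f=y_i$, and let $P_f\subset P$ be the set where $f\ne0$. The class of $f$ is $M$ plus a multiple of $\xi$. So the part of $R[1/f]$ with $m=0$ is
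\[
\bigoplus_{j\in\Z}H^0(P_f,\cO(j\xi)).
\]
For $f=x$, this is the ring of sections of $\bigoplus_{j\ge0}\Sym^jN^*$ over the affine plane $\{x\ne0\}\subset\PP(A)$. For $f=y_i$, it is the ring of sections of $\cS$ over the affine open set $\{y_i\ne0\}\subset Q$. These identifications agree on overlaps. The other two cases follow from the same argument on $P'$, where $\xi'=-\xi$.
\end{proof}

\begin{lem}\label{Fano}
For $0\ne x\in A^*$, the divisor $\Delta=\{x=0\}\in|L|$ is prime and $X\setminus\Delta\cong\Aff^4$. Moreover $\Pic X=\Z L$ and $L=-K_X$.
\end{lem}

\begin{proof}
The divisor of $x$ on $P$ is prime. So if $x$ divides a product of two bihomogeneous elements of $R$, it divides one of them. For a $\Z^2$-graded ring this implies that $xR$ is a prime ideal. Hence $\Delta$ is a prime divisor.

Its complement $X_x$ is a rank two vector bundle over $\Aff^2$. Such a bundle is trivial \cite{Ses}, so $X_x\cong\Aff^4$. It follows that $\Pic X$ is generated by $\Delta$.

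Let $\Pi\cong\PP(A)$ be the zero section of $\Tot N$. The sections $x$ define the projection $\Tot N\to\PP(A)$, so $L|_\Pi=\cO(1)$. By \eqref{seq},
\begin{equation}\label{chern}
c(N)=1-2\eta+7\eta^2 .
\end{equation}
Thus $-K_X|_\Pi=\cO(3-2)$, and $-K_X=L$.
\end{proof}

This proves that $X$ is a Fano fourfold with $\Pic X=\Z K_X$. It also proves Theorem~\ref{Main}(i) and the base point freeness in (iii).

\section{Invariants}

\subsection{Fixed points and Chern numbers}
By Lemma~\ref{charts}, the fixed locus consists of the zero sections $\Pi,\Pi'$, six points in $Y$ and six points in $Y'$. These four sets are disjoint, because the sections of $L$ that do not vanish at a fixed point cannot have different weights. The tangent weights are those of $(*)$.

The Bia\l ynicki-Birula decomposition \cite{BB} gives the Poincar\'e polynomial
\[
(1+q^2+q^4)+12q^4+q^4(1+q^2+q^4).
\]
So $b_3=0$ and $b_4=14$.

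We compute Chern numbers by localization \cite{AB}, with the equivariant parameter set equal to $1$. By \eqref{chern}, the equivariant classes restrict as follows.
\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
component & $c_1(X)$ & $c_2(X)$ & Euler class of the normal bundle\\ \hline
$\Pi$ & $2+\eta$ & $1+4\eta+4\eta^2$ & $1-2\eta+7\eta^2$\\
a point of $Y$ & $1$ & $-3$ & $2$\\ \hline
\end{tabular}
\end{center}
The primed components contribute the same amounts as the unprimed ones. Hence
\[
c_1^4=2\left(40+6\cdot\tfrac12\right)=86,\qquad c_1^2c_2=2\left(61-6\cdot\tfrac32\right)=104 .
\]
Riemann--Roch and Kodaira vanishing give $h^0(-K_X)=1+(2\cdot86+104)/12=24$.

\subsection{Automorphisms}
Decompose $H^0(X,T_X)$ into weight spaces. On $\Tot N$, a vector field that lowers the degree along the fibres kills the functions from the base, so it is a section of $N$. It vanishes by Lemma~\ref{stable}. The same argument on $\Tot N'$ excludes the opposite sign. So $\Aut^0(X)$ commutes with $\C^*$ and acts on $\Tot N$ by bundle automorphisms.

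The induced action on $P$ preserves each $C_i$. The action on $\PP(A)$ therefore preserves each $L_i$ and is trivial. Lemma~\ref{stable} now gives $\Aut^0(X)=\C^*$.

\subsection{Moduli}
Replacing $(A,U)$ by $(gA,hU)$, with $g,h\in(\C^*)^6$, does not change $P$ or $X$. Conversely, $X$ determines its $\C^*$-action up to inversion. Hence it determines the unordered pair of threefolds $P,P'$, each with its two polarizations.

We have $H^0(P,\eta)=A^*$, and $H^0(P,H)=(\C^6)^*$ by \eqref{seq}. The curves $C_i$ determine the coordinates $x_i$ and $y_i$ up to scaling and a common permutation. Finally, $U$ is spanned by the products $xy$ for $([x],[y])\in P$.

So each isomorphism class comes from finitely many orbits of pairs $(A,U)$. The number of moduli is $(9-5)+(8-5)=7$. This completes the proof of Theorem~\ref{Main}.

\section{The converse}

We prove Theorem~\ref{Converse}. Let $X$ be as in its statement, and put $L=-K_X$. After making the action effective, $(*)$ holds by Theorem~\ref{Lindsay}. Let $\Pi$ be the plane with weights $(1,1)$ and $N$ its normal bundle. Let $p_1,\dots,p_6$ be the points with weights $(-1,-1,1,2)$.

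By \cite{BB}, the points tending to $\Pi$ as $\lambda\to0$, $\lambda\in\C^*$, form an open set $\Tot N$ whose complement has dimension two. Hence $L|_\Pi=\cO(1)$ and $c_1(N)=-2$, and
\[
H^0(X,L^m)=\bigoplus_{k\ge0}H^0\big(\Pi,(\Sym^kN^*)(m)\big).
\]
It remains to identify $\cK:=N(-1)$ with a bundle of the form \eqref{seq}.

Let $N'$ be the normal bundle of the other plane. Localization of the classes $1$ and $c_1(X)$ gives $c_2(N)+c_2(N')=14$ and $c_2(N)=c_2(N')$. So $\chi(N^*)=0$. The case $m=0$ above gives $H^0(N^*)=0$. By Serre duality $H^2(N^*)=H^2(N^*(-1))=0$, and then $H^1(N^*)=0$.

Thus $\cK^*=N^*(1)$ is $0$-regular with six sections. The kernel of its evaluation map has no intermediate cohomology, so it splits by Horrocks' criterion. It has rank $4$, degree $-4$ and no sections, and is therefore $\cO(-1)^4$. Dualizing gives
\[
0\to\cK\to W\otimes\cO\to\C^4\otimes\cO(1)\to0,\qquad\dim W=6 .
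\]
As $c_2(\cK)\ne0$, the space $W$ embeds in $\Hom(\C^3,\C^4)$. Let $P=\PP(\cK)\subset\PP^2\times\PP(W)$, with classes $\eta,H,\xi$ as before. The curves contracted by $H$ correspond to the rank one elements of $W$, taken up to scalars.

\begin{claim}
There are exactly six such curves.
\end{claim}

\begin{proof}
We have $P=(\Tot N\setminus\Pi)/\C^*$, and $H$ descends from $L$ with the linearization that has weight zero at the $p_i$. The points tending to $p_i$ as $\lambda\to\infty$ form a plane $S_i\cong\Aff^2$. The sum of the tangent weights is strictly larger at the limit $\lambda\to0$ of a nontrivial orbit than at its limit $\lambda\to\infty$. So $S_i\setminus\{p_i\}\subset\Tot N\setminus\Pi$. Since $L$ is equivariantly trivial on $S_i$, the image of $S_i\setminus\{p_i\}$ in $P$ is a curve contracted by $H$. These six curves are disjoint.

Conversely, a contracted curve $C$ is a line with $\xi\cdot C=-1$, so its preimage in $\Tot N\setminus\Pi$ is $\Aff^2\setminus\{0\}$. Choose a section $y$ of $H$ without zeros on $C$. The preimage lies in the affine variety $X_y$, so the inclusion extends to $\Aff^2$. The origin goes to a fixed point of $X_y$, which must be some $p_i$. Hence $C$ is one of the six curves.
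\end{proof}

Write the rank one elements as $a_i\otimes b_i$, with $a_i\in(\C^3)^*$ and $b_i\in\C^4$. No two $a_i$ and no two $b_i$ are proportional, since otherwise $W$ would contain a pencil of rank one elements. It follows that any three of the tensors are independent. If three of the $a_i$ had a common zero in $\PP^2$, the three tensors would lie in one fibre of $\cK$, which has dimension two. So any three $a_i$ are independent.

Suppose that there is a minimal linear relation among $r$ of the tensors. By Sylvester's rank inequality, the $b_i$ involved span a space of dimension at most $r-3$. Hence $r=5$ or $r=6$.
\begin{itemize}
\item If $r=5$, then $\PP(W)$ contains a $\PP^3$ inside $\PP((\C^3)^*\otimes\C^2)=\PP^5$. It meets the Segre threefold in an infinite set, contrary to the claim.
\item If $r=6$, then a five-dimensional subspace of $W$ takes values in a hyperplane of $\C^4$. So $W\otimes\cO\to\C^4\otimes\cO(1)$ fails to be onto along a line, which is also impossible.
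\end{itemize}

The six tensors therefore form a basis of $W$, and $\cK$ is defined by $\sum y_ia_i(x)b_i=0$. Let $A$ be the image of $x\mapsto(a_i(x))_i$, and let $U$ be the space of linear relations among the $b_i$. The Pl\"ucker coordinates of $A$ are nonzero because any three $a_i$ are independent. Surjectivity at the points $a_i=a_j=0$ shows that any four $b_i$ are independent, so the Pl\"ucker coordinates of $U$ are nonzero too. Thus $\cK$ is the bundle \eqref{seq}, and $X\cong X(A,U)$. \qed

\end{document}
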